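# Resurgence and Borel summability of the perturbative invariants of all hyperbolic knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Dimofte–Garoufalidis series of every cusped hyperbolic 3-manifold is resurgent and Borel summable. Its Borel singularities lie in finitely many arithmetic progressions. When the gluing equations have no solutions at infinity and no degenerate solutions, the singularities are logarithmic, the Stokes constants are integers, and convergent state integrals are finite integer combinations of Borel sums. The proofs apply to formal Gaussian integrals of quantum dilogarithms in any dimension.

## 1. Introduction

Dimofte and Garoufalidis [DG] attach a formal power series to an ideally triangulated cusped hyperbolic 3-manifold. Garoufalidis, Storzer and Wheeler [GSW] proved that it is a topological invariant. It conjecturally gives the all-orders volume conjecture, and it is the asymptotic part of the quantum modular forms of [GZ].

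The conjecture that this series is resurgent goes back to Garoufalidis [Ga]. Garoufalidis, Gu and Mariño [GGM] predicted integer Stokes constants and a relation between its Borel sums and the state integrals of [AK]. An, Garoufalidis and Li [AGL, §5.2] leave Borel resummation open for the $(-2,3,7)$ pretzel knot.

The best previous result I know is due to Fantini and Wheeler [FW]. They prove resurgence and summability for a two-parameter family of one-dimensional integrals, which covers the knots $4_1$ and $5_2$. A single quantum dilogarithm was treated in [GK]. I recall that Andersen, Fantini, Kontsevich and Wheeler have announced work in higher dimensions, but I know of no written account. Here we prove resurgence and summability in every dimension, and hence for every hyperbolic knot.

### Setting

Fix a symmetric matrix $Q\in\mathbb Q^{N\times N}$, and $\nu\in\mathbb Q^N$, $b\in\mathbb C^N$, $c\in\mathbb C$. Write $\hbar=2\pi i/k$ and $z_j=e^{2\pi i w_j}$, and put
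$$\ell(w)=\frac{\mathrm{Li}_2(e^{2\pi i w})}{2\pi i},\qquad S(w)=\sum_{j=1}^N\ell(w_j)+\pi i\,w^TQw+2\pi i\,\nu\cdot w .$$
A *branch* of $S$ is a local determination on $(\mathbb C\setminus\mathbb Z)^N$ plus $2\pi i(\mathbf n\cdot w+n_0)$, with $\mathbf n\in\mathbb Z^N$ and $n_0\in\mathbb Z$. A *critical point* $P$ is a branch together with a zero of its gradient
$$\partial_jS=-\log(1-z_j)+2\pi i(Qw+\nu)_j .$$
We write $\sigma_P$ for the critical value. Let
$$\hat\psi(w,k)=\frac{\hbar}{48}-\sum_{r\ge1}\frac{B_{2r}(1/2)}{(2r)!}\hbar^{2r-1}\mathrm{Li}_{2-2r}(e^{2\pi i w}).$$
At a nondegenerate critical point $P$, formal Gaussian integration defines a series $\Phi_P=\sum_{r\ge0}\phi_rk^{-r}$, up to sign, by
$$\int \exp\Big(-kS(w)+2\pi i\,b\cdot w+\frac ck+\sum_j\hat\psi(w_j,k)\Big)dw=\Big(\frac{2\pi}k\Big)^{N/2}e^{-k\sigma_P}\,\Phi_P(k).\tag{1}$$
The Borel transform of $\Phi_P$, and the Borel sum of (1) in direction $\vartheta$, are
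$$\mathcal B_P(\zeta)=\sum_r\phi_r\frac{(\zeta-\sigma_P)^r}{r!},\qquad \mathcal S_P^\vartheta(k)=\Big(\frac{2\pi}k\Big)^{N/2}k\int_{\sigma_P}^{\sigma_P+e^{i\vartheta}\infty}e^{-k\zeta}\mathcal B_P(\zeta)\,d\zeta .$$

In all sequences below, both the point and the branch may vary.

- $\Sigma$ is the set of finite limits of $S(w)$ along sequences with $(1+|w|)\,|\nabla S(w)|\to0$. It contains all critical values.
- The data are *tame* if $\operatorname{Im}w$ is bounded along every sequence with $\nabla S\to0$. This says that there are no solutions at infinity.
- A value $\sigma\in\Sigma$ is *Morse* if $\operatorname{Im}w$ is bounded along every sequence with $\nabla S\to0$ and $S\to\sigma$, and all critical points with value $\sigma$ are nondegenerate.

Put $C_0=N\pi/12$.

### Results

**Theorem A.** *The set $\Sigma$ is a finite union of cosets of $2\pi i\mathbb Z$ in the strip $|\operatorname{Re}\zeta|<C_0$. For tame data it is the set of critical values. For arbitrary data and every nondegenerate critical point $P$:*

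1. *$\mathcal B_P$ converges near $\sigma_P$ and continues analytically along every path in $\mathbb C\setminus\Sigma$.*
2. *Each branch of $\mathcal B_P$ on a half-plane $\pm\operatorname{Re}\zeta>C_0$ grows at most exponentially in closed sectors with non-vertical sides. Hence $\Phi_P$ is Borel summable along every open ray from $\sigma_P$ that misses $\Sigma$.*
3. *Near a Morse value $\sigma$, each branch of $\mathcal B_P$ has the form*
$$\frac{\log(\zeta-\sigma)}{2\pi i}\sum_{\sigma_{P'}=\sigma}n_{P'}\,\mathcal B_{P'}(\zeta)+\text{holomorphic},$$
*where the sum is finite and $n_{P'}\in\mathbb Z$.*

For $0<\operatorname{Re}w<1$ and $k=\mathsf b^{-2}>0$, let $\psi(w,k)$ be the Borel sum of $\hat\psi$. By [GK, Theorem 1.3],
$$e^{-k\ell(w)+\psi(w,k)}=e^{\hbar/48}\,\Phi_{\mathsf b}\big(i(w-\tfrac12)/\mathsf b\big)^{-1},$$
where $\Phi_{\mathsf b}$ is Faddeev's quantum dilogarithm and $\ell$ is the principal branch. For $\alpha\in(0,1)^N$, the *state integral* $Z_\alpha(k)$ is the integral (1) over $\alpha+i\mathbb R^N$, with the principal branch of $S$ and with $\psi$ in place of $\hat\psi$.

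**Theorem B.**

1. *Suppose that $\operatorname{Re}S(\alpha+ix)\ge\varepsilon|x|-C$ for some $\varepsilon>0$, and that all points of $\Sigma$ are Morse. Let $|\vartheta|<\pi/2$ be such that no line of direction $e^{i\vartheta}$ contains two points of $\Sigma$. Then, for large $k$, $Z_\alpha$ is a finite sum $\sum n_P\,\mathcal S_P^\vartheta$ with $n_P\in\mathbb Z$.*
2. *Suppose that the principal branch has a critical point $P$ with real part $\alpha\in(0,\frac12)^N$, and that $\operatorname{Re}\sigma\le\operatorname{Re}\sigma_P$ for all $\sigma\in\Sigma$. Then $Z_\alpha=\pm\mathcal S^0_P$ for large $k$. Up to this sign, (1) is the asymptotic expansion of $Z_\alpha$ on every ray with $|\arg k|<\pi$.*

**Corollary C.** *The Dimofte–Garoufalidis series of every cusped hyperbolic 3-manifold is resurgent. In the Borel plane of $\hbar$, its singularities lie in finitely many cosets of $4\pi^2\mathbb Z$, and it is Borel summable along every ray that misses them. For a tame geometric triangulation, the Neumann–Zagier state integral $Z_\alpha$ is, up to sign, the Borel sum of the geometric series.*

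For non-tame data, I do not prove that the singularities occur only at Chern–Simons values of flat connections. Nor do I identify the Stokes constants with the 3D-index, as [GGM] predict.

### Method

We write the quantum dilogarithm as an infinite product of Gamma functions and replace finitely many of them by Euler integrals. This gives a single-valued phase function with a harmless amplitude. A gradient estimate, uniform in the number of Gamma functions, yields the analytic continuation. An explicit complex dilation yields the growth bound.

The thimble method and the gradient condition are due to Pham and Malgrange. The treatment of Gamma functions as exponential integrals follows Kontsevich–Soibelman [KS]. The dilation is modelled on Aguilar–Combes complex scaling. The convexity used for Theorem B(2) is the one used in [BW].

## 2. The set Σ

Choose an integer $d\ge1$ such that $dQ/2$ and $d\nu$ are integral. Translation of $w$ by $d\mathbb Z^N$ permutes the branches of $S$. So in the definition of $\Sigma$ we may assume $0\le\operatorname{Re}w_j<d$.

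Cover $\{-1<\operatorname{Re}w<d\}\setminus\mathbb Z$ by its upper half, its lower half and the vertical strips between consecutive integers. Fix a determination of $S$ on each product of these sets. Each determination has bounded $\operatorname{Im}\nabla S$, so only finitely many $\mathbf n$ can occur when $|\nabla S|\le1$.

Modulo constants in $2\pi i\mathbb Z$, we are left with finitely many functions. By the inversion and reflection formulas for $\mathrm{Li}_2$, they are definable in the o-minimal structure $\mathbb R_{\mathrm{an},\exp}$ (see [DM]). Applying the next lemma to their real and imaginary parts shows that $\Sigma/2\pi i\mathbb Z$ is finite. The lemma is essentially D'Acunto's theorem [DA].

**Lemma 1.** *A definable $C^1$ function $f$ on an open subset of $\mathbb R^m$ has only finitely many finite limits along sequences with $(1+|x|)|\nabla f|\to0$.*

*Proof.* For $\rho\ge1$, let $E(\varepsilon,\rho)$ be the set of values of $f$ at points with $\rho\le1+|x|\le2\rho$ and $\rho|\nabla f|\le\varepsilon$. Choose a section of $f$ over $E(\varepsilon,\rho)$ through such points, definably in $(\varepsilon,\rho)$. By cell decomposition, it consists of a uniformly bounded number of points and $C^1$ arcs with monotone coordinates. Its length is therefore $O(\rho)$. So $E(\varepsilon,\rho)$ is a union of boundedly many intervals, of total length at most $C\varepsilon$.

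A limit along a bounded sequence lies in $\bigcap_\varepsilon\overline{E(\varepsilon,2^l)}$ for some $l\in\mathbb N$, which is a null set. For fixed $\varepsilon$, the endpoints of the intervals converge in $[-\infty,\infty]$ as $\rho\to\infty$, by the monotonicity theorem. So limits along unbounded sequences lie in a set of measure at most $C\varepsilon$, for every $\varepsilon$. The set of limits is thus null and definable, hence finite. ∎

Put $x=\operatorname{Im}w$. Let $D(z)=\operatorname{Im}\mathrm{Li}_2(z)+\log|z|\arg(1-z)$ be the Bloch–Wigner function. On every branch, differentiation gives
$$\operatorname{Re}S-x\cdot\nabla_x\operatorname{Re}S=\frac1{2\pi}\sum_jD(z_j).\tag{2}$$
Since $|D|<1.02<\pi^2/6$, the set $\Sigma$ lies in $|\operatorname{Re}\zeta|<C_0$.

Suppose that $S\to\sigma$ and $\nabla S\to0$ with $x$ bounded. Since $\operatorname{Re}\partial_jS=-\log|1-z_j|-2\pi(Qx)_j$, each $z_j$ stays away from $1$. After translation, a subsequence converges to a critical point of one fixed branch. This proves the assertion of Theorem A about tame data.

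Put $\delta(\zeta)=\min(1,\operatorname{dist}(\zeta,\Sigma))$. Call a compact set $K\subset\mathbb C$ *good* if all points of $K\cap\Sigma$ are Morse. In particular, $K$ is good if it misses $\Sigma$. For good $K$ there is $\kappa>0$ such that
$$(1+|w|)\,|\nabla S|\ge2\kappa\,\delta(S)^{1/2}\quad\text{whenever $S(w)$ is sufficiently near $K$.}\tag{3}$$
Otherwise there is a sequence with $(1+|w|)|\nabla S|=o(\delta(S)^{1/2})$ along which $S$ tends to a Morse value $\sigma$. By the previous paragraph it subconverges, after translation, to a nondegenerate critical point. Near that point $|\nabla S|\ge\mathrm{const}\cdot|S-\sigma|^{1/2}$, a contradiction.

## 3. Unfolding the quantum dilogarithm

Let $\mu(x)=\log\Gamma(x+\frac12)-x\log x+x-\frac12\log2\pi$. In closed subsectors of $|\arg x|<\pi$ it has the odd asymptotic series
$$\hat\mu(x)=\sum_{r\ge1}\frac{B_{2r}(1/2)}{2r(2r-1)}x^{1-2r}=-\frac1{24x}+O(x^{-3}).$$
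Differentiating $\mathrm{Li}_0(e^{2\pi iw})=-\frac12-\frac1{2\pi i}\sum_m(w-m)^{-1}$, summed symmetrically, gives
$$\hat\psi(w,k)=\sum_{m\in\mathbb Z}\hat\mu\big(k(w-m)\big).\tag{4}$$
With $g(t)=e^t-1-t$, Euler's integral reads
$$\int_{\mathbb R}e^{-kug(t)}\sqrt u\,e^{t/2}dt=\sqrt{2\pi/k}\;e^{\mu(ku)}\qquad(k>0,\ \operatorname{Re}u>0).\tag{5}$$
The formal Gaussian version of (5), with $\hat\mu$, holds for all $u\ne0$.

Fix an integer $M\ge2$. We treat the terms $|m|\le M$ of (4) by (5), and keep the others as an amplitude.

### The phase

Put $u_{jm}=w_j-m$ and introduce variables $s_{jm}\in\mathbb C$, for $1\le j\le N$ and $|m|\le M$. Unmarked sums run over these pairs, and we often drop the indices. Consider
$$\ell_M(w)=\ell(w)+\sum_{|m|\le M}\big((w-m)\log(w-m)-(w-m)\big),$$
with principal branches in the upper half-plane. Its second derivative is $-\pi i-\pi\cot\pi w+\sum_{|m|\le M}(w-m)^{-1}$. So it extends holomorphically to $U=\mathbb C\setminus\{w\in\mathbb R:|w|\ge M+1\}$.

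Let $X=U^N\times\mathbb C^{N(2M+1)}$. Its dimension is $n=2p$, where $p=N(M+1)$. On $X$ define
$$W=\sum_j\ell_M(w_j)+\pi i\,w^TQw+2\pi i\,\nu\cdot w+\sum(e^{s}-us),\qquad \omega=e^{2\pi ib\cdot w+\sum s/2}\,dw\,ds .$$
Where all $u\neq0$, choose any logarithms and put $t=s-\log u$. Then, for a branch $S$ determined by this choice,
$$W=S(w)+\sum u\,g(t),\qquad \partial_{w_j}W=\partial_jS-\sum_mt_{jm},\qquad\partial_sW=e^s-u.\tag{6}$$
The derivatives here are taken in the coordinates $(w,s)$. So the critical points of $W$ are the points with $t=0$ over critical points of $S$. They have the same critical values, and they are nondegenerate exactly when those of $S$ are.

### The amplitude

Put
$$a(w,k)=\exp\Big(\frac ck+\sum_j\sum_{m>M}\big[\mu(k(m+w_j))-\mu(k(m-w_j))\big]\Big).$$
This is holomorphic wherever $k$ and all $k(m\pm w_j)$ avoid $(-\infty,0]$. Let $\hat a=\sum a_r(w)k^{-r}$ be its asymptotic series.

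**Lemma 2.**

(i) *Let $w=\alpha+i\lambda x$ with $\alpha,x$ real and $|\alpha_j|<M/2$. Let $\arg\lambda$ and $\arg(k\lambda)$ lie in a compact subset of $(-\frac\pi2,\frac\pi2)$. Then $a(w,k)$ is defined, and uniformly bounded for $|k|\ge1$.*

(ii) *The function $\mathcal A(w,\xi)=\sum a_r(w)\xi^r/r!$ is holomorphic for $|\operatorname{Re}w_j|<M/2$ and $|\xi|<\pi M$. It extends along $\xi\ge0$ with an exponential bound, locally uniformly in $w$, and $a=k\int_0^\infty e^{-k\xi}\mathcal A\,d\xi$ for large $k>0$.*

*Proof.* (i) We have $k(m\pm w_j)=k\lambda\,(\lambda^{-1}(m\pm\alpha_j)\pm ix_j)$, and the last factor has positive real part. So these numbers lie in a closed subsector of $|\arg|<\pi$. Also $|m\pm w_j|\ge\mathrm{const}\cdot(m+|w_j|)$. By the expansion of $\mu$, the $m$-th term is $O(|w_j|(m+|w_j|)^{-2}+m^{-3})$. The sum of these is uniformly bounded.

(ii) Binet's formula gives
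$$\mu(ku)=\int_0^\infty e^{-k\xi}\,u^{-1}f(\xi/u)\,d\xi,\qquad f(\xi)=\frac1\xi\Big(\frac1{2\sinh(\xi/2)}-\frac1\xi\Big).$$
The poles of $f$ are at $2\pi i\mathbb Z\setminus0$, and $|m\pm w_j|>M/2$. The difference of the kernels $u^{-1}f(\xi/u)$ at $u=m\pm w_j$ is $O(m^{-2})$. This holds locally uniformly in $w$, and uniformly for $\xi\geq0$ or $\xi$ in a compact subset of the disc $|\xi|<\pi M$. So $\log a$ is the Laplace transform of a function $F$ that is holomorphic on the disc and bounded on $\xi\ge0$. Take $\mathcal A=1+\sum_{r\ge1}1*F^{*r}/r!$, where $*$ is convolution. ∎

### Lifting paths

The main point of the next lemma is that $\kappa$ does not depend on $M$.

**Lemma 3.** *Let $K$ be good, let $\kappa$ be as in (3), and let $M>2L$. Near $Y=\{|w|\le L,\ W\in K\setminus\Sigma\}\subset X$ there is a smooth vector field $v$ of type $(1,0)$ with*
$$dW(v)=1,\qquad|dw(v)|\le\frac{1+|w|}{\kappa\,\delta(W)^{1/2}},\qquad|v|\le\frac{C_{K,L,M}}{\delta(W)^{1/2}} .$$

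*Proof.* Write $\delta=\delta(W)$. We claim that for some $\eta>0$ every point of $Y$ satisfies
$$|\partial_sW|>\eta\,\delta^{1/2}\qquad\text{or}\qquad(1+|w|)|\partial_wW|>\kappa\,\delta^{1/2}.$$
Otherwise there is a sequence in $Y$ with $e^s-u=o(\delta^{1/2})$ along which the second inequality fails. Then
$$\sum_ms_{jm}=\ell_M'(w_j)+2\pi i(Qw+\nu)_j-\partial_{w_j}W$$
is bounded. Each $\operatorname{Re}s_{jm}$ is bounded above, because $e^s-u\to0$. Hence each is also bounded below, and all $u_{jm}$ stay away from $0$.

We can therefore choose the logarithms so that $t=o(\delta^{1/2})$. By (6), the corresponding branches satisfy $S=W+o(\delta)$ and $\nabla S=\partial_wW+o(\delta^{1/2})$. This contradicts (3) and proves the claim.

Where the first inequality holds, use the field $\overline{\partial_sW}/|\partial_sW|^2$ in the $s$-directions. Where the second holds, use $\overline{\partial_wW}/|\partial_wW|^2$ in the $w$-directions. Patch them with a partition of unity. ∎

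A path $\gamma$ is lifted by integrating the field $\dot\gamma\,v$. Gronwall's inequality gives the following consequence.

> **(Lift)** Given a good $K$ and constants $L_0,J$, take $L>(1+L_0)e^{J/\kappa}$ and any $M>2L$. Every path in $K\setminus\Sigma$ with $\int\delta^{-1/2}|d\zeta|\le J$ lifts through $W$, starting from any point over its origin with $|w|\le L_0$. The lift stays in $|w|<L$ and has length at most $C_{K,L,M}J$.

The integral $\int\delta^{-1/2}|d\zeta|$ is bounded uniformly over line segments in $K$, including those that end on $\Sigma$.

## 4. Analytic continuation and Stokes constants

### Proof of Theorem A(1)

Choose coordinates near $P$ with $S-\sigma_P=\sum_j y_j^2$, and put $y_{jm}=\sqrt u\;t\sqrt{g(t)/t^2}$. By (6), $W-\sigma_P=y\cdot y$ for $y\in\mathbb C^n$. The $|u_{jm}|$ are bounded below uniformly in $m$. So this chart contains a ball whose radius is independent of $M$, and on that ball $|w|\le L_0$ with $L_0$ independent of $M$.

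Let $\gamma$ be a piecewise smooth path that starts with a short segment $[\sigma_P,\sigma_P+\varepsilon e^{i\vartheta}]$ and then avoids $\Sigma$. Here $\varepsilon$ is independent of $M$. Choose $L$ by (Lift) for the rest of $\gamma$. Then choose $M>2L$ with $\pi M>\operatorname{diam}\gamma+1$.

Start with the disc $\{y\in e^{i\vartheta/2}\mathbb R^n:|y|^2\le\varepsilon\}$ and transport its boundary along $\gamma$. For each point $\zeta$ of the path we get a compact $n$-dimensional disc $\Gamma_\zeta$, the *thimble*. It lies over the part of $\gamma$ that precedes $\zeta$, and $\partial\Gamma_\zeta\subset W^{-1}(\zeta)$. Define
$$H(\zeta)=\int_{\Gamma_\zeta}\mathcal A(w,\zeta-W)\,\omega .$$

Since $dW\ne0$ on $\partial\Gamma_\zeta$, we can move $\zeta$ in a small complex disc by attaching a collar. Holomorphic $n$-forms are closed and vanish on the fibres of $W$, so the integral does not depend on the collar. Moving the boundary contributes $d\zeta\int_{\partial\Gamma_\zeta}\mathcal A\,\omega/dW$ to $dH$, which is complex linear. Thus $H$ is an analytic continuation along $\gamma$.

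Near $\sigma_P$, expand the integrand in the coordinates $y$. For a multi-index $I$,
$$\int_{y\in\mathbb R^n,\ y\cdot y\le\xi}y^I\frac{(\xi-y\cdot y)^r}{r!}\,dy=\frac{\xi^{p+r+|I|/2}}{(p+r+|I|/2)!}\int_{\mathbb R^n}y^Ie^{-y\cdot y}dy ,$$
and both sides vanish for odd $|I|$. So $H$ is holomorphic at $\sigma_P$, and it is the Borel transform of the formal Gaussian integral of $e^{-kW}\hat a\,\omega$.

Integrate first over the variables $t$, using (4) and (5). This shows that the formal integral equals $(2\pi/k)^pe^{-k\sigma_P}\Phi_P$, for a suitable orientation. Hence $H$ vanishes to order $p$ at $\sigma_P$, and
$$H^{(p)}=(2\pi)^p\,\mathcal B_P .\tag{7}$$
This proves A(1). ∎

We record a consequence. Suppose that $\gamma$ ends at $\zeta_1$, and that $\operatorname{Re}\zeta\le R=\operatorname{Re}\zeta_1$ on $\gamma$. By Fubini's theorem,
$$k\int_\gamma e^{-k\zeta}H\,d\zeta=\int_{\Gamma_{\zeta_1}}\Big(k\int_W^{\zeta_1}e^{-k\zeta}\mathcal A(w,\zeta-W)\,d\zeta\Big)\omega .$$
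Inside the disc $|\zeta-W|<\pi M$, replace the inner path by a horizontal segment followed by a vertical one. By Lemma 2(ii), the bracket is $e^{-kW}a+O(ke^{-kR})$. Integrating by parts $p$ times gives, as $k\to+\infty$,
$$\int_{\Gamma_{\zeta_1}}e^{-kW}a\,\omega=\Big(\frac{2\pi}k\Big)^pk\int_\gamma e^{-k\zeta}\mathcal B_P\,d\zeta+O(ke^{-kR}).\tag{8}$$

### Proof of Theorem A(3)

Let $\gamma$ end with a segment running into a Morse value $\sigma$. Since $\delta^{-1/2}$ is integrable on this segment, one $M$ serves for the whole path. By (Lift), the thimbles $\Gamma_\zeta$ stay in a fixed compact subset of $X$ as $\zeta\to\sigma$.

A compact neighbourhood of that subset contains finitely many critical points of $W$ over $\sigma$, all nondegenerate. Outside Morse balls around them, transport near $\sigma$ moves points by $O(|\zeta-\sigma|)$. So the local Picard–Lefschetz theorem for integrals applies ([Ph], [AGV]). For even $n$, and a holomorphic $n$-form $\Omega_\zeta$ depending holomorphically on $\zeta$, it states that
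$$\int_{\Gamma_\zeta}\Omega_\zeta=\frac{\log(\zeta-\sigma)}{2\pi i}\sum_ln_l\int_{\Delta_{l,\zeta}}\Omega_\zeta+\text{holomorphic}.$$
Here the $\Delta_{l,\zeta}$ are the small thimbles of those critical points. The integer $n_l$ is, up to sign, the intersection number of $\partial\Gamma_\zeta$ with $\partial\Delta_{l,\zeta}$.

Take $\Omega_\zeta=\mathcal A(w,\zeta-W)\omega$. The integrals on the right are the functions $H$ of those critical points, and they vanish to order $p$ at $\sigma$. Differentiating $p$ times therefore creates no poles, and (7) gives A(3). ∎

## 5. Exponential growth: proof of Theorem A(2)

Complex conjugation, combined with $(w,k,\zeta)\mapsto(-\bar w,-\bar k,-\bar\zeta)$, turns the data $(Q,\nu,b,c)$ into $(Q,-\nu,\bar b,-\bar c)$. So it suffices to treat $\operatorname{Re}\zeta>C_0$.

Any branch on this half-plane is reached by a path $\gamma$ whose part in $\operatorname{Re}\zeta\ge C_0$ is a final horizontal segment, ending on $\operatorname{Re}\zeta=5C_0$. Fix $M$ and the thimble $\Gamma$ for this path. We will stretch $\Gamma$ to infinity and read off the growth of $\mathcal B_P$ from the resulting integral.

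### Step 1. A complex dilation

The critical values of $g$ are the points of $2\pi i\mathbb Z$. On the line $\operatorname{Im}t=\pi l$, $l\in\mathbb Z$, we have $\operatorname{Im}g=-\pi l$. Also $g$ is proper on closed horizontal strips. So any path on which $g$ is bounded is itself bounded. It follows that every local inverse of $g$ extends over the whole half-plane $\operatorname{Re}>0$ or $\operatorname{Re}<0$ in which it starts.

Let $\operatorname{Re}\lambda>0$. Take a point $(w,s)$ with $|w|<M/2$ and all $u\ne0$. Write $w=\alpha+ix$ and $g(t)=g_1+ig_2$ in real and imaginary parts. Define $\Theta_\lambda(w,s)=(w_\lambda,s_\lambda)\in X$ by continuation from $\lambda=1$ in the equations
$$w_\lambda=\alpha+i\lambda x,\qquad g(t_\lambda)=\lambda g_1+ig_2,\qquad s_\lambda=t_\lambda+\log u_\lambda .$$
If $g_1=0$, set $t_\lambda=t$. Since $g(t+2\pi i)=g(t)-2\pi i$, the definition is independent of the choice of logarithms. It is holomorphic in $\lambda$.

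We claim that
$$W\circ\Theta_\lambda=ih_0+\lambda h_1+i\lambda^2h_2+E_\lambda,\qquad|E_\lambda|\le C_0,\tag{9}$$
where $h_0,h_1,h_2$ are **real** functions independent of $\lambda$.

The sign of $\operatorname{Im}w_{\lambda,j}$ is that of $x_j$. If $x_j\ge0$, express $\ell$ through the principal value of $\mathrm{Li}_2(e^{2\pi iw})$. If $x_j<0$, use
$$\mathrm{Li}_2(e^{2\pi iw})=-\mathrm{Li}_2(e^{-2\pi iw})+2\pi^2(w^2-w+\tfrac16).$$
The remaining dilogarithms have arguments in the closed unit disc, so each is bounded by $\pi^2/6$. Thus $S(w_\lambda)=i\Pi(\alpha+i\lambda x)+E_\lambda$, where $\Pi$ is a real quadratic polynomial and $|E_\lambda|\le C_0$. This has the form (9). So does each term
$$u_\lambda\, g(t_\lambda)=(\operatorname{Re}u+i\lambda\operatorname{Im}u)(\lambda g_1+ig_2).$$
This proves the claim.

Choose logarithms with bounded imaginary part. Then $ug(t)=e^s-u-us+u\log u$ is bounded on $\Gamma$. Hence $h_0,h_1,h_2$ are bounded on $\Gamma$.

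### Step 2. Regularity

Perturb $\Gamma$ to a smooth map from a closed ball such that it and its boundary are transverse to all intersections of the hyperplanes $u_{jm}=0$. We can keep $\operatorname{Re}W\ge4C_0$ on the boundary during the perturbation. Then (8) holds with error $O(e^{-4C_0k})$. By (9) at $\lambda=1$,
$$h_1\ge3C_0\quad\text{on }\partial\Gamma.\tag{10}$$

In this step, implied constants are locally bounded in $\lambda$, and grow at most polynomially as $\lambda\to\infty$ in closed subsectors of $\operatorname{Re}\lambda>0$.

If $g_1\neq0$, the map $\lambda\mapsto t_\lambda$ is univalent on the right half-plane, with derivative $g_1/g'(t_\lambda)$. Koebe's distortion theorem gives $g'(t)/g'(t_\lambda)=O(1)$. On $\Gamma$, $\operatorname{Re}t$ is bounded below, so
$$|g_1/g'(t)|\le1+|\operatorname{Re}t|\,/\,|e^{\operatorname{Re}t}-1|$$
is bounded. Differentiating the definition of $t_\lambda$ gives
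$$g'(t_\lambda)\,dt_\lambda=\lambda\operatorname{Re}(g'(t)dt)+i\operatorname{Im}(g'(t)dt)+g_1d\lambda .$$
Hence $dt_\lambda=O(|dt|+|d\lambda|)$ and $t_\lambda-t=O(|g_1/g'(t)|)$. In particular $t_\lambda$ is continuous across $g_1=0$, and $\Theta$ is locally Lipschitz away from the hyperplanes $u=0$. Moreover $e^{s_\lambda}=u_\lambda(g(t_\lambda)+1+t_\lambda)=O(1)$.

For each $j$, at most one $u_{jm}$ is small. By transversality we can use polar coordinates $u=\rho e^{i\varphi}$ on $\Gamma$ for the small ones. In these coordinates,
$$dw_{\lambda,j}=O(1)\,d\rho+O(\rho),\qquad ds_{\lambda,jm}=O(\rho^{-1})\,d\rho+O(1).$$
The wedge product of these two forms is $O(1)$, and its restriction to $\rho=\eta$ is $O(\eta)$.

Therefore the pull-back of $\omega$ is integrable on $\Gamma$, and on the product of $\partial\Gamma$ with a segment of values of $\lambda$. Its density is $O(e^{C|\lambda|})$, with $C$ independent of $\arg\lambda$. Stokes' theorem holds for the homotopy $\Theta$: remove the tubes $\rho<\eta$ and let $\eta\to0$.

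### Step 3. A function on the cut plane

Let $k=|k|e^{i\theta}$ with $|\theta|<\pi$, and take $\lambda=re^{-i\theta/2}$ with $r\ge1$. Then $k\lambda^2$ is real, so (9) gives
$$\operatorname{Re}(k\,W\circ\Theta_\lambda)\ge|k|\big(r\,h_1\cos\tfrac\theta2-|h_0\sin\theta|-C_0\big).\tag{11}$$
Put $I(\lambda,k)=\int_{\Theta_\lambda\Gamma}e^{-kW}a\,\omega$. The amplitude is bounded by Lemma 2(i).

By Stokes' theorem, the change of $I$ as $r$ varies is the integral over the chain swept out by $\partial\Gamma$. By (10), (11) and Step 2, its density in $r$ is at most
$$C_\theta\exp\big((C+1)r-|k|(3C_0r\cos\tfrac\theta2-C|\sin\theta|-C_0)\big).$$
Here $C_\theta$ is locally bounded in $\theta$. So for some $k_0$ the limit
$$Z(k)=\frac1k\Big(\frac k{2\pi}\Big)^p\lim_{r\to\infty}I(rk^{-1/2},k)$$
exists locally uniformly on $|k|\cos\frac\theta2>k_0$. It is holomorphic there, because $\Theta_\lambda$ is holomorphic in $\lambda$.

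We bound the integral at $r=1$ by (11) as well. Since $|\sin\theta|\le2\cos\frac\theta2$, there is a constant $C_1$ with
$$|Z(k)|\le C_\theta|k|^pe^{\chi(\theta)|k|},\qquad\chi(\theta)=C_0+C_1\cos\tfrac\theta2.\tag{12}$$
For $\theta=0$, the swept chain contributes $O(e^{-2C_0k})$. So (8) gives
$$Z(k)=\int_\gamma e^{-k\zeta}\mathcal B_P\,d\zeta+O(k^pe^{-2C_0k})\qquad(k\to+\infty).\tag{13}$$
Although $C_1$ depends on $\Gamma$, the limit of $\chi(\theta)$ as $\theta\to\pm\pi$ is always $C_0$.

### Step 4. Laplace inversion

Fix a large $k_1>0$. Let $G_\theta(\zeta)=\int e^{k\zeta}Z(k)\,dk$, taken along a path from $k_1$ that eventually follows the ray $\arg k=\theta$. By (12), $G_\theta$ is holomorphic on the half-plane $\operatorname{Re}(e^{i\theta}\zeta)<-\chi(\theta)$.

If $|\theta-\theta'|<\pi$, then $G_\theta=G_{\theta'}$ on the overlap, by the theorems of Phragmén–Lindelöf and Cauchy. So the $G_\theta$ with $0\le\pm\theta<\pi$ glue to a function $G_\pm$. Its domain contains $\{\pm\operatorname{Im}\zeta\gg0\}$ and the whole half-plane $\operatorname{Re}\zeta>C_0$.

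By (13),
$$G_0(\zeta)=\int_\gamma\frac{e^{k_1(\zeta-\xi)}}{\xi-\zeta}\mathcal B_P(\xi)\,d\xi+\big(\text{a function holomorphic on }\operatorname{Re}\zeta<2C_0\big).$$
In the strip $C_0<\operatorname{Re}\zeta<2C_0$, this expression equals $G_+$ above $\gamma$ and $G_-$ below $\gamma$, by analytic continuation. The jump formula for Cauchy integrals gives
$$2\pi i\,\mathcal B_P=G_+-G_-$$
on that part of $\gamma$, and hence on all of $\operatorname{Re}\zeta>C_0$.

Take a closed sector with non-vertical sides in this half-plane. For $\theta$ close to $\pi$, it lies in the domains of $G_\theta$ and $G_{-\theta}$, at positive distance from their boundaries. Both functions are $O(e^{C|\zeta|})$ there. This is the growth bound.

Finally, a ray from $\sigma_P$ that misses $\Sigma$ is not vertical, because $\sigma_P+2\pi i\mathbb Z\subset\Sigma$. Borel summability follows, and Theorem A is proved. ∎

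## 6. State integrals: proof of Theorem B

In case (2), the Hessian of $x\mapsto\operatorname{Re}S(\alpha+ix)$ is $2\pi\operatorname{diag}(\operatorname{Im}\frac{z_j}{1-z_j})>0$. So $P$ is nondegenerate and is the unique minimum of a strictly convex function. Thus $\operatorname{Re}S(\alpha+ix)\ge\varepsilon|x|-C$ holds in both cases.

**Reduction to real $k$.** By (4) and Binet's formula,
$$\psi(w,k)=\mu(kw)+\sum_{m\ge1}\big[\mu(k(m+w))-\mu(k(m-w))\big].$$
For complex $k$, integrate over $\alpha+ik^{-1/2}\mathbb R^N$. There $\psi$ is bounded, as in Lemma 2(i). Formulas (9) and (11) hold for $S$ alone, with $h_0$ bounded and $h_1\ge\varepsilon|x|-C-C_0$. So $Z_\alpha$ is holomorphic and of exponential type for large $|k|$ in every closed subsector of $|\arg k|<\pi$.

The same is true of the Borel sums in Theorem B. To see this, rotate the tail of the integration ray, using A(2).

A function of exponential type on a right half-plane vanishes identically if it decays faster than every exponential on the real axis. It therefore suffices to prove each identity up to $O(k^Ce^{-kR})$ as $k\to+\infty$, for every large $R$, with constants depending on $R$.

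**Lifting the contour.** For $m\le0$, let $t_{jm}$ run over $\mathbb R$ and use (5). For $m\ge1$ we have $\operatorname{Re}u<0$. In that case let $t_{jm}$ run over the curve $e^{\operatorname{Re}t}=\operatorname{Im}t/\sin\operatorname{Im}t$, $|\operatorname{Im}t|<\pi$, on which $g\le0$. Hankel's formula for $1/\Gamma$ gives (5) on this curve, with $\pm e^{-\mu(-ku)}$ in place of $e^{\mu(ku)}$.

We obtain a cycle $\mathcal C\cong\mathbb R^n$ in $X$ with
$$Z_\alpha=\Big(\frac k{2\pi}\Big)^{p-N/2}\int_{\mathcal C}e^{-kW}a\,\omega,\qquad\operatorname{Re}W=\operatorname{Re}S+\sum|\operatorname{Re}u|\,|g(t)|\ \text{ on }\mathcal C .$$

Fix $R$, and call a chain *controlled* if $|w|$ and $|W|$ are bounded on it independently of $M$. On $\mathcal C\cap\{\operatorname{Re}W\le R\}$, the vector $x$ is bounded, so $|u|\le C|\operatorname{Re}u|$. Hence this is a compact controlled cycle relative to $\{\operatorname{Re}W\ge R\}$. Homologous relative cycles have the same integral up to $O(e^{-kR})$.

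Below we apply (Lift) a fixed number of times, which preserves control. So $M$ can be chosen after all the bounds.

**Case (1).** Let $r_1<\dots<r_q$ be the real parts of the points of $\Sigma$, and let $r_0=-\infty$. Suppose that a controlled relative cycle lies in $\{\operatorname{Re}W>r_{l-1}\}$. Lifting horizontal segments pushes it into $\{\operatorname{Re}W\ge r_l-\varepsilon\}$, for any $\varepsilon>0$. By (Lift), it stays in a compact set independent of $\varepsilon$.

For small $\varepsilon$, a short gradient flow of $\operatorname{Re}W$ pushes the cycle above the level $r_l$, except inside finitely many Morse balls. In each ball,
$$\operatorname{Re}W=r_l+|\operatorname{Re}y|^2-|\operatorname{Im}y|^2 .$$
Contracting $\operatorname{Im}y$ leaves an integer multiple of the local thimble, modulo chains above the level $r_l$.

Extend these thimbles in direction $\vartheta$ up to $\operatorname{Re}W=R$, and subtract them. What remains is homologous to a controlled relative cycle in $\{\operatorname{Re}W>r_l\}$. After the last level, (Lift) pushes the remainder into $\{\operatorname{Re}W\ge R\}$. By (8),
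$$Z_\alpha=\sum n_P\,\mathcal S_P^\vartheta+O(k^Ce^{-kR}).$$

It remains to see that the finite sum is independent of $R>C_0$. Take the difference of two such sums, divide by $k(2\pi/k)^{N/2}$, and apply the transform $G_0$ of Step 4. The result is holomorphic on $\operatorname{Re}\zeta<R$, for the smaller of the two values of $R$. Its jumps across the disjoint rays $\sigma+e^{i\vartheta}\mathbb R_+$ therefore vanish. So the two sums agree.

**Case (2).** Take $\varepsilon>0$ small and independent of $M$. On $\mathcal C\cap\{\operatorname{Re}W\le\operatorname{Re}\sigma_P+\varepsilon\}$, the point $w$ is close to $P$ and $\sum|ug(t)|=O(\varepsilon)$. So this set lies in the Morse ball of §4.

Contracting $\operatorname{Im}y$ turns it into an integer multiple of the local thimble, modulo chains in $\{\operatorname{Re}W\ge\operatorname{Re}\sigma_P+\varepsilon\}$. The multiple is $\pm1$, by comparing the leading terms of Laplace's method.

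Subtract this multiple of the thimble over $[\sigma_P,\,R+i\operatorname{Im}\sigma_P]$. What remains is homologous to a controlled relative cycle in $\{\operatorname{Re}W\ge\operatorname{Re}\sigma_P+\varepsilon\}$. That half-plane misses $\Sigma$, so (Lift) pushes the cycle into $\{\operatorname{Re}W\ge R\}$. By (8), $Z_\alpha=\pm\mathcal S_P^0$.

The function $\mathcal B_P$ is holomorphic on $\operatorname{Re}\zeta>\operatorname{Re}\sigma_P$. So the ray can be rotated to any direction $|\vartheta|<\pi/2$, and Watson's lemma gives the expansion on $|\arg k|<\pi$. ∎

## 7. Hyperbolic 3-manifolds

### Proof of Corollary C

Write the gluing equations as $A\log z+B\log z''=\pi i\nu'$, where $z''=1-1/z$. By [GSW, §§2.2–2.3], every cusped hyperbolic 3-manifold has such data at its geometric solution, with both $B$ and $\Lambda=-B^{-1}A+\operatorname{diag}\frac1{1-z_j}$ invertible. Put
$$Q=1-B^{-1}A,\qquad\nu=\tfrac12\big(B^{-1}\nu'-(1,\dots,1)^T\big).$$
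The geometric solution is then a critical point $P$ of $S$, with Hessian $2\pi i\Lambda$. Conversely, every critical point solves the gluing equations, as one sees by multiplying $\nabla S=0$ by $B$ and exponentiating.

In the variable $y=\log z+x\hbar^{1/2}$, the integrand defining the series in [GSW, §1] is, up to normalisation,
$$\exp\Big(-\frac{y^TQy}{2\hbar}-\frac{2\pi i\,\nu\cdot y}\hbar+b'\cdot y+c'\hbar-\sum_j\sum_{r\ge0}\frac{B_r}{r!}\hbar^{r-1}\mathrm{Li}_{2-r}(e^{y_j})\Big),$$
with $b',c'$ rational. The substitution $y_j=2\pi iw_j+\hbar/2$ replaces $B_r$ by $B_r(1/2)$. Otherwise it changes only $b'$, $c'$ and a constant factor. So the series is $\Phi_P/\phi_0$ for suitable $b,c$, and Theorem A applies. The Borel variable of $\hbar$ is $2\pi i(\zeta-\sigma_P)$, which gives the period $4\pi^2$.

For a geometric triangulation, $P$ lies on the principal branch and has real part in $(0,\frac12)^N$. If the data are tame, (2) shows that each $\sigma\in\Sigma$ satisfies $2\pi\operatorname{Re}\sigma=\sum D(z_j)$ for a solution $z$ of the gluing equations. This sum is the volume of the holonomy representation of $z$, and is at most the hyperbolic volume [Fr]. So Theorem B(2) applies. ∎

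### The $(-2,3,7)$ pretzel knot

Take $\nu=(\frac12,\frac12,0)$ and the following matrix, which I recall from [GSWZ]:
$$Q=\begin{pmatrix}1&0&1\\0&1&2\\1&2&4\end{pmatrix}.$$
Integrate out $w_1$ and $w_2$ with the formal Fourier identity of [GSW]. For suitable $b,c$, this gives the series of [AGL, Theorem 5], up to constant factors and $\hbar\mapsto-\hbar$. The critical equations are
$$z_1^{-1}=1-z_3,\qquad z_2^{-1}=1-z_3^2,\qquad(1-z_3)\,z_1^{-1}z_2^{-2}z_3^{-4}=1 .$$
They reduce to $(z_3^3-z_3+1)(z_3^3-2z_3^2-z_3+1)=0$, which is the equation of [AGL] in the variable $-z_3$. Its six roots are simple, so all critical points are nondegenerate.

If $\nabla S\to0$, then $z_1^{-1}=1-z_3(1+o(1))$ and $z_2^{-1}=1-z_3^2(1+o(1))$, and the left side of the third equation tends to $1$. That side would tend to $\infty$ if $z_3\to0$ or $z_3\to\infty$, and to $0$ if $z_3\to\pm1$. So all $z_j$ stay away from $0$ and $\infty$, and the data are tame.

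By Theorem A, all six series of [AGL] are resurgent and Borel summable. Their singularities are logarithmic, lie at critical values, and have integer Stokes constants.

## References

- [AGL] N. An, S. Garoufalidis, S. Y. Li, *Algebraic aspects of holomorphic quantum modular forms*, arXiv:2403.02880.
- [AGV] V. Arnold, S. Gusein-Zade, A. Varchenko, *Singularities of Differentiable Maps II*, Birkhäuser, 1988.
- [AK] J. E. Andersen, R. Kashaev, *A TQFT from quantum Teichmüller theory*, Comm. Math. Phys. 330 (2014).
- [BW] F. Ben Aribi, K. H. Wong, *The Andersen–Kashaev volume conjecture for FAMED geometric triangulations*, arXiv:2410.10776.
- [DA] D. D'Acunto, *Valeurs critiques asymptotiques d'une fonction définissable dans une structure o-minimale*, Ann. Polon. Math. 75 (2000).
- [DG] T. Dimofte, S. Garoufalidis, *The quantum content of the gluing equations*, Geom. Topol. 17 (2013).
- [DM] L. van den Dries, C. Miller, *Geometric categories and o-minimal structures*, Duke Math. J. 84 (1996).
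- [Fr] S. Francaviglia, *Hyperbolic volume of representations of fundamental groups of cusped 3-manifolds*, Int. Math. Res. Not. (2004).
- [FW] V. Fantini, C. Wheeler, *Summability for state integrals of hyperbolic knots*, arXiv:2410.20973.
- [Ga] S. Garoufalidis, *Chern–Simons theory, analytic continuation and arithmetic*, Acta Math. Vietnam. 33 (2008).
- [GGM] S. Garoufalidis, J. Gu, M. Mariño, *The resurgent structure of quantum knot invariants*, arXiv:2007.10190.
- [GK] S. Garoufalidis, R. Kashaev, *Resurgence of Faddeev's quantum dilogarithm*, arXiv:2008.12465.
- [GSW] S. Garoufalidis, M. Storzer, C. Wheeler, *Perturbative invariants of cusped hyperbolic 3-manifolds*, arXiv:2305.14884.
- [GSWZ] S. Garoufalidis, P. Scholze, C. Wheeler, D. Zagier, *The Habiro ring of a number field*, arXiv:2412.04241.
- [GZ] S. Garoufalidis, D. Zagier, *Knots, perturbative series and quantum modularity*, arXiv:2111.06645.
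- [KS] M. Kontsevich, Y. Soibelman, *Analyticity and resurgence in wall-crossing formulas*, Lett. Math. Phys. 112 (2022).
- [Ph] F. Pham, *Singularities of Integrals*, Springer, 2011.
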